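\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,breaklinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ag}{\mathsf A_g}
\newcommand{\hhat}{\widehat h}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[The relative Bogomolov conjecture and CM fibers]{The relative Bogomolov conjecture for abelian schemes with dense CM fibers}
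\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cA\lra S$ be an abelian scheme of relative dimension $g$ over $\Qbar$ whose fibers with complex multiplication are Zariski dense in $S$. Let $X\subset\cA$ be a subvariety of dimension less than $g$ which dominates $S$ and generates $\cA$. We prove that the points of $X$ of sufficiently small N\'eron--Tate height are not Zariski dense. This is the relative Bogomolov conjecture for all Kuga families and their dominant base changes. A special case is Zhang's conjecture on small specializations over arbitrary covers of Shimura curves, including Mumford's families with endomorphism ring $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GHT}, Ghioca, Hsia and Tucker deduced an elliptic version of the Ailon--Rudnick theorem \cite{AR} from a result of DeMarco and Mavraki \cite{DM}: two independent sections of elliptic surfaces cannot have heights tending to zero along the same infinite sequence of parameters. They remarked that their argument would apply to abelian schemes once this result was known for abelian varieties. The missing statement is a case of the relative Bogomolov conjecture. In this paper we prove that conjecture, in all dimensions, for the abelian schemes whose moduli fill out a Shimura variety.

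Throughout, $S$ is an irreducible quasi-projective variety over $\Qbar\subset\C$, and $\pi:\cA\lra S$ is an abelian scheme of relative dimension $g\ge1$ with a symmetric, relatively ample line bundle $L$. We write $\hhat$ for the fiberwise N\'eron--Tate height on $\cA(\Qbar)$. An irreducible closed subvariety $X\subset\cA$ is \emph{generating} if $\pi(X)=S$ and no irreducible component of its geometric generic fiber lies in a proper algebraic subgroup. The following conjecture of Dimitrov, Gao and Habegger \cite[Conjecture~1.2]{DGH2} extends one made by Zhang \cite[\S4]{ZhangICM}.

\begin{conjecture}
\label{RBC}
If $X\subset\cA$ is generating and $\dim X<g$, then there exists $\epsilon>0$ such that $\{x\in X(\Qbar):\hhat(x)\le\epsilon\}$ is not Zariski dense in $X$.
\end{conjecture}

Our main result is the following.

\begin{thm}
\label{main}
Assume that the points $t\in S(\Qbar)$ for which $\cA_t$ has complex multiplication are Zariski dense in $S$. Then Conjecture~\ref{RBC} holds for every $X\subset\cA$.
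\end{thm}

By the Andr\'e--Oort theorem \cite{Tsi}, the hypothesis means that the image of $S$ in the moduli space of abelian varieties is dense in a special subvariety. Thus Theorem~\ref{main} covers the Kuga families over Shimura varieties of Hodge type, together with all their dominant base changes, ramified or not. Nothing is assumed about the endomorphisms of the generic fiber or about degenerations. On the other hand, we do not prove Conjecture~\ref{RBC} over other bases, such as a general curve in the moduli space.

For a section over a curve we obtain the following case of Zhang's conjecture.

\begin{cor}
\label{cor:zhang}
Let $S$ be a curve and $g\ge2$. Assume that the geometric generic fiber of $\cA$ is simple and that infinitely many fibers have complex multiplication. Then for each nontorsion section $P$ there exists $\epsilon>0$ such that $\hhat(P_t)>\epsilon$ for all but finitely many $t\in S(\Qbar)$.
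\end{cor}

This applies to Mumford's families of fourfolds \cite{Mum}, whose generic endomorphism ring is $\Z$, over any finite cover of the base. An example for Theorem~\ref{main} with a two-dimensional base is the family of Jacobians of the Picard curves $y^3=x(x-1)(x-u)(x-v)$. Since our hypothesis is preserved by products, we also get a uniform statement.

\begin{thm}
\label{uniform}
Let $\cA$ be as in Theorem~\ref{main}, assume that it has no nonzero isotrivial factor, and fix a projective immersion of $\cA$. For every $\delta$ there exist $\epsilon>0$ and $\delta'$ with the following property. If $X\subset\cA$ is generating, $\dim X<g$ and $\deg X\le\delta$, then the points of $X$ with $\hhat\le\epsilon$ lie on a hypersurface of degree at most $\delta'$ not containing $X$. In particular, if $X$ is a curve, there are at most $\delta\delta'$ such points.
\end{thm}

When $S$ is a point, Conjecture~\ref{RBC} is the theorem of Ullmo \cite{Ull} and Zhang \cite{Zhang}. DeMarco and Mavraki \cite{DM} proved it for curves in products of elliptic surfaces, and K\"uhne \cite{Kuh} for all subvarieties of fibered products of elliptic curves, over any base. These last two proofs compare equilibrium measures coming from different factors; as K\"uhne explains, his argument breaks down for simple families. For torsion points the conjecture is a theorem of Masser and Zannier \cite{MZ} when $X$ is a curve, and of Gao and Habegger \cite{GH} in general. Ge \cite{Ge} has obtained a bounded height theorem in the direction of Zhang's conjecture.

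Our proof uses an auxiliary polynomial and one ordinary prime $p$. A Hecke correspondence at $p$ lifts Frobenius, as in the Eichler--Shimura relation. Pulling $X$ back by its powers gives many subvarieties with dense small points, all congruent to $X$ at a fixed positive proportion of the places above $p$. Multiplication by $p^r$ brings them within distance $O(p^{-r})$ of one another. The hypothesis $\dim X<g$ lets us construct a polynomial of small height, and of small degree along the base, vanishing to high order on one of them. It must then vanish on all of them, and a zero estimate shows that $X$ is not generating.

Extrapolation by Frobenius congruences goes back to Dobrowolski \cite{Dob}. It was developed by David and Hindry \cite{DH} for CM abelian varieties, and by Amoroso and David \cite{AD} and Galateau \cite{Gal} for the Bogomolov problem in a fixed group. The stability of a Shimura variety under the canonical lift of Frobenius is known from the work of Noot \cite{Noot} and Moonen \cite{Moo}; we prove the version that we need. Our zero estimate follows the pattern of Philippon's \cite{Phi} and ends with a stabilizer argument of Hindry \cite{Hin}.

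Section~\ref{sec:prelim} contains reductions and a Liouville inequality. In Section~\ref{sec:hecke} we construct the Hecke translates of $X$, and in Section~\ref{sec:proof} we prove Theorem~\ref{main}. In Section~\ref{sec:appl} we prove Theorem~\ref{uniform} and return to the problem of \cite{GHT}.

\section{Preliminaries}
\label{sec:prelim}

Until the end of Section~\ref{sec:proof} we suppose that Theorem~\ref{main} is false, and we fix a counterexample $X\subset\cA$ with $g$ minimal.

\subsection{Reduction to a non-degenerate subvariety}
We may shrink $S$, make a generically finite base change, apply an isogeny, and change $L$. So we may assume that $\cA$ is principally polarized and has a symplectic level $3$ structure. Let $\Ag$ be the corresponding fine moduli scheme over $\Z[1/3,\zeta_3]$. The closure of the image of $X$ in the universal family is again a counterexample. Hence we may assume that $\cA$ is the universal family over a dense open subset $S$ of a closed subvariety $M$ of $\Ag\otimes\Qbar$. Since its CM points are dense, $M$ is special \cite{Tsi}. Put
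\[
m=\dim S,\qquad d=\dim X\le g-1,\qquad D=m+g.
\]
By \cite{Zhang} we have $m\ge1$.

Recall that $X$ is \emph{non-degenerate} if the Betti map has generic rank $2d$ on $X$. Suppose that this fails. By Gao's criterion \cite[Theorem~1.1]{Gao}, after a finite base change there is an abelian subscheme, of relative dimension $g'$ say, such that the image of $X$ under the modular map of the quotient has dimension less than $d-g'$. We have $g'>0$ because $X$ already lies in the universal family. The image is generating and has dense small points, and quotients of CM abelian varieties are CM. This contradicts the minimality of $g$. So $X$ is non-degenerate.

\subsection{Models and heights}
\label{ss:models}
We take for $L$ the square of the pullback of the Poincar\'e bundle along the graph of the polarization. It is relatively very ample, and $[n]^*L\cong L^{\otimes n^2}$ for all $n$. After shrinking, $S$ is a smooth closed subvariety of some $\mathbb A^N\subset\bP^N$, the bundle $L$ embeds $\cA$ in $S\times\bP^N$, and the invariant vector fields along the fibers have a basis $\partial_1,\dots,\partial_g$.

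Choose $t_*\in S(\Qbar)$ whose fiber $A_*$ is CM, and a commutative semisimple subalgebra $\mathcal E\subset\End(A_*)\otimes\Q$ of degree $2g$. Fix a Galois number field $K\ni\zeta_3$ which splits $\mathcal E$, and over which $X$, $t_*$, the endomorphisms of $A_*$ and the data above are defined. We take $K$ so large that $\Gal(\Qbar/K)$ acts on the Tate module $T_3A_*$ through the Mumford--Tate group of $A_*$ (see \cite{Del}).

Everything spreads out over a ring $\mathfrak o=O_K[1/N_0]$. We may assume that the model of $S$ is smooth and is open in the closure of $M$ in $\Ag\otimes\mathfrak o$. We may also assume that, at every prime $\mathfrak p$ of $\mathfrak o$, the reductions $\bar S$ and $\bar X$ are geometrically integral and $\bar X\lra\bar S$ is dominant and separable. The generic point of $\bar X$ defines a discrete absolute value $|\cdot|$ on $K(X)$, the \emph{Gauss norm} at $\mathfrak p$. We normalize it by $|p|=1/p$, where $p$ is the residue characteristic.

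Let $h$ denote the absolute logarithmic Weil height in the given coordinates. By \cite[Theorem~A]{Sil},
\begin{equation}
\label{eq:tate}
h(x)\le\hhat(x)+O\bigl(1+h(\pi(x))\bigr)\qquad(x\in\cA(\Qbar)).
\end{equation}
Fix a sequence $x_i\in X(\Qbar)$ with $\hhat(x_i)\to0$ which is generic, meaning that each proper closed subset of $X$ contains only finitely many terms. Since $X$ is non-degenerate, $h(\pi(x))=O(1+\hhat(x))$ on a dense open subset of $X$ \cite[Theorem~1.6]{DGH1}. Hence $h(x_i)$ is bounded.

\subsection{Degrees}
For $b\ge1$ define
\[
\iota_b:\cA\lra(\bP^N)^3,\qquad \iota_b(x)=(\pi(x),x,[b]x).
\]
Let $Z$ be an irreducible subvariety of $\cA$, or of one of its reductions. Let $B$ and $L_b$ be the pullbacks of the hyperplane classes under $\pi$ and $[b]$, on any projective birational model of $Z$ where the maps under consideration are morphisms. These classes are nef. Put
\[
H_b=B+L_1+L_b,\qquad \deg_bZ=(H_b^{\dim Z}\cdot Z).
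\]
Thus $\deg_bZ$ is the degree of $\iota_b(Z)$ in the Segre embedding. An inequality between classes means that the difference is $\Q$-linearly equivalent to an effective divisor. Intersection numbers of nef classes respect such inequalities.

On the closure of $\iota_n(\cA)$ over $\mathfrak o$, the isomorphism $[n]^*L\cong L^{\otimes n^2}$ and its inverse have poles only along the hyperplane at infinity of the first factor, of order at most $c_n$, say. Pulling back by $\iota_n\circ[b]$ gives
\begin{equation}
\label{eq:cn}
-c_nB\le L_{nb}-n^2L_b\le c_nB.
\end{equation}
Summing this with $n=2$, we get, for powers of two $b\le b'$,
\begin{equation}
\label{eq:cauchy}
-c_2b^{-2}B\le b'^{-2}L_{b'}-b^{-2}L_b\le c_2b^{-2}B.
\end{equation}
The constants depend neither on $Z$ nor on the characteristic. From now on, $b$ is always a power of two.

\begin{lemma}
\label{lem:degrees}
There is a constant $C$ such that, for all $b$ and all irreducible $Z\subset\cA$, we have $H_b\le C(B+L_b)$ and
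\[
\deg_bZ\le Cb^{2\dim Z}\deg_1Z,\qquad \deg_bZ\le C\deg_{2b}Z,\qquad b^{2g}\le\deg_b\cA\le Cb^{2g}.
\]
For each fixed $n\ge1$ we also have $\deg_1[n]Z=O(\deg_1Z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:cauchy}, the class $H_b$ is bounded by a constant multiple of each of $B+L_b$, $b^2H_1$ and $H_{2b}$. On $\cA$ we have $H_b^D\ge B^mL_b^g\ge b^{2g}$. Since $[b]$ has degree $b^{2g}$, we also have $(B+L_b)^D=b^{2g}(B+L_1)^D$. The last assertion follows from \eqref{eq:cn} with $b=1$.
\end{proof}

\subsection{A Liouville inequality}
\label{ss:liouville}

\begin{prop}
\label{prop:gauss}
For all but finitely many $\mathfrak p$ there exists $\kappa>0$ such that
\[
\kappa\log|a|\le\liminf_{i\to\infty}h(a(x_i))\qquad\text{for all }a\in K(X)^*.
\]
\end{prop}

\begin{proof}
Put $v_b=b^{-2d}(L_b^d\cdot X)$ and $\bar v_b=b^{-2d}(L_b^d\cdot\bar X)$. Non-degeneracy is equivalent to $v:=\lim v_b>0$ \cite[\S6.2]{YZ}. For $b'\ge b$, \eqref{eq:cauchy} gives
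\[
b^{-2}L_b\le b'^{-2}L_{b'}+c_2b^{-2}B,\qquad b'^{-2}L_{b'}\le L_1+c_2B.
\]
Hence $\bar v_{b'}\ge\bar v_b-Cb^{-2}\deg_1\bar X$, with $C$ independent of $\mathfrak p$, $b$ and $b'$. Fix $b$ with $v_b-Cb^{-2}\deg_1X\ge v/2$. For all but finitely many $\mathfrak p$ we have $\bar v_b=v_b$ and $\deg_1\bar X=\deg_1X$. For these primes, $\bar v_{b'}\ge v/2$ for every $b'\ge b$.

We now use the equidistribution theorem of Yuan and Zhang \cite[Theorem~6.2.3]{YZ}. It says that the Galois orbits of a generic sequence with $\hhat\to0$ on a non-degenerate subvariety converge, on the Berkovich space of $X$ over $K_{\mathfrak p}$, to the canonical probability measure $\mu$. By its construction \cite[\S3.6, \S6.1]{YZ}, $\mu$ is the weak limit of the measures $v^{-1}b'^{-2d}c_1(L_{b'})^d$ attached to the closures of $\iota_{b'}(X)$ over $\mathfrak o$. Such a measure has mass $\bar v_{b'}/v\ge1/2$ at the point $\xi$ given by the Gauss norm.

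We may assume $|a|>1$. Choose a continuous function $0\le\chi\le1$ with $\chi(\xi)=1$, compactly supported in the open set where $a$ is regular and has absolute value greater than $|a|^{1/2}$. Then $\int\chi\,d\mu\ge1/2$. So, for large $i$, at least a third of the conjugates of $a(x_i)$ over $K$ have $\mathfrak p$-adic absolute value greater than $|a|^{1/2}$. The proposition follows with $\kappa=1/(6[K:\Q])$.
\end{proof}

Let $\mathfrak p$ be such a prime. Let $\Omega$ be an algebraic closure of $\Qbar(X)$, and extend the Gauss norm from $K(X)$ to $\Omega$. A finite extension $K'\subset\Omega$ of $K(X)$ is the function field of a finite \'etale cover of a dense open subset of $X$. We call the $\Qbar$-points of this cover above $x_i$ the \emph{test points of $K'$ of index $i$}.

\begin{cor}
\label{cor:liouville}
Let $K'/K(X)$ have degree $n$ and residue degree $f$. Let $a\in K'^*$, and assume that $h(a(y))\le h_0$ for all test points $y$ of sufficiently large index. Then
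\[
\log|a|\ge-\frac{n}{\kappa f}\,(h_0+\log2).
\]
\end{cor}

\begin{proof}
Assume $|a|<1$. At least $f$ of the $n$ embeddings of $K'$ in $\Omega$ over $K(X)$ preserve the absolute value. By Gauss's lemma, some coefficient $c$ of the characteristic polynomial of $1/a$ satisfies $|c|\ge|a|^{-f}$. For large $i$, the number $c(x_i)$ is, up to sign, an elementary symmetric function of the $n$ numbers $1/a(y)$. So its height is at most $n(h_0+\log2)$. Apply Proposition~\ref{prop:gauss} to $c$.
\end{proof}

\section{Hecke translates of the generic point}
\label{sec:hecke}

We fix a sufficiently large prime $p$ which splits completely in $K$, a prime $\mathfrak p$ above it, and the valued field $\Omega$ of \S\ref{ss:liouville}. We write $\Frob$ for the Frobenius endomorphism of a scheme over $\F_p$. From now on, $C$ denotes a positive constant depending only on the data fixed so far; its value may change from line to line.

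\subsection{Lifting Frobenius}
Call $t\in S(\Omega)$ a \emph{Gauss point} if it is integral and reduces to a generic point of $\bar S$. Let $\Sigma_s(t)$ be the group of $p^s$-torsion points of $\cA_t$ which reduce to zero.

\begin{prop}
\label{prop:hecke}
For each $s\ge0$, the finite \'etale $S$-scheme of subgroups of $\cA[p^s]$, considered over $K$, has a geometrically irreducible component $T_s$ such that the following hold for every Gauss point $t$.
\begin{enumerate}
\item[(i)] $\cA_t$ has ordinary reduction, and $(t,\Sigma_s(t))$ is a generic point of $T_s$.
\item[(ii)] $\cA_t/\Sigma_s(t)=\cA_{t^{(s)}}$ for a Gauss point $t^{(s)}$. The quotient map multiplies the polarization by $p^s$, is defined over $K(t,\Sigma_s(t))$, and reduces to $\Frob^s$.
\item[(iii)] $[K(t,\Sigma_s(t)):K(t^{(s)})]\le Cp^{sm}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda=\Z^{2g}$, with its standard symplectic form. As $M$ is special, $M(\C)$ is the image of a connected component $\cD$ of a Shimura subdatum with group $G\subset\mathrm{GSp}(\Lambda_\Q)$. Let $\Gamma$ consist of the elements of $G(\Q)\cap\mathrm{Sp}(\Lambda)$ which preserve $\cD$ and are trivial modulo $3$. The map $\Gamma\backslash\cD\lra M(\C)$ is finite. Choose $\tau_*\in\cD$ above $t_*$, so that $\Lambda=H_1(A_*(\C),\Z)$.

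Since $p$ is large, the Frobenius endomorphism of $A_*$ modulo $\mathfrak p$ lifts to an element $\varpi\in\mathcal E\cap\End(A_*)$, by the theory of complex multiplication (see \cite{ST}). It acts on $T_3A_*$ as an element of $\Gal(\Qbar/K)$. Therefore $\varpi\in G(\Q)$ and $\varpi\equiv1\pmod3$. It has multiplier $p$, and it fixes $\tau_*$, so it preserves $\cD$.

The eigenvalues of $\varpi$ on $\mathrm{Lie}\,A_*$ are integers of $K$ dividing $p$. They lie in $\mathfrak p$, because Frobenius has zero differential, so they have valuation exactly $1$. By duality, the other $g$ eigenvalues on $\Lambda_\C$ are $\mathfrak p$-adic units. Thus $A_*$ has ordinary reduction, and $\ker\varpi^s$ is the connected part of $A_*[p^s]$.

Let $\mathfrak g=\mathrm{Lie}\,G$. On the Hodge components $\mathfrak g^{-1,1}$, $\mathfrak g^{0,0}$ and $\mathfrak g^{1,-1}$ at $\tau_*$, the eigenvalues of $\Ad\varpi$ lie in $K$ and have valuations $1$, $0$ and $-1$ respectively. Moreover $\dim\mathfrak g^{-1,1}=m$. Put $U=G(\Q_p)\cap\mathrm{GL}(\Lambda\otimes\Z_p)$. Since $K_{\mathfrak p}=\Q_p$, there is a lattice $\mathfrak l\subset\mathfrak g\otimes\Q_p$ spanned by eigenvectors, which we may take as small as we like. Then $U\cap\varpi^sU\varpi^{-s}$ contains $\exp(\mathfrak l\cap\Ad(\varpi^s)\mathfrak l)$, whose Haar measure is $p^{-sm}$ times that of $\exp\mathfrak l$. As $\varpi$ is an automorphism of $\Lambda[1/p]$, we conclude that
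\begin{equation}
\label{eq:index}
[\Gamma:\Gamma\cap\varpi^s\Gamma\varpi^{-s}]\le[U:U\cap\varpi^sU\varpi^{-s}]\le Cp^{sm}.
\end{equation}

Let $T_s$ be the connected component containing $(t_*,\ker\varpi^s)$. It is smooth and has a $K$-point, so it is geometrically irreducible. The subgroups it parametrizes are maximal isotropic in $\cA[p^s]$. The quotient, with the induced principal polarization and level structure, therefore defines a morphism $\beta_s:T_s\lra\Ag$. Over $\C$, the map $\tau\mapsto(\tau,\varpi^{-s}\Lambda/\Lambda)$ sends a Zariski open subset of $(\Gamma\cap\varpi^{-s}\Gamma\varpi^s)\backslash\cD$ dominantly to $T_s$. Its composition with $\beta_s$ is $\tau\mapsto\varpi^s\tau$. So $\beta_s$ maps $T_s$ dominantly to $M$, with degree at most $Cp^{sm}$ by \eqref{eq:index}.

Let $R\cong\Z_p[[u_1,\dots,u_m]]$ be the completed local ring of the model of $S$ at the reduction of $t_*$. The connected part of $\cA[p^s]$ over $R$ is finite flat of order $p^{sg}$, with \'etale quotient. Modulo $p$ it is the kernel of the $s$-th relative Frobenius. It defines a section of the scheme of subgroups over the connected scheme $\mathrm{Spec}\,R[1/p]$. This section passes through $(t_*,\ker\varpi^s)$, so it lands in $T_s$.

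The $p$-adic valuation of $R$ induces on $K(S)$ the valuation given by the generic point of $\bar S$. For any Gauss point $t$, the field $K(t)$ is isomorphic to this valued field, and the isomorphism extends to algebraic closures. This proves (i). The point $t^{(s)}:=\beta_s(t,\Sigma_s(t))\in M(\Omega)$ is an integral point of $\Ag$. It reduces to $\Frob^s(\bar t)$, which is a generic point of $\bar S$. Since the model of $S$ is open in the closure of $M$, it is a Gauss point. This proves (ii), and (iii) is the bound for $\deg\beta_s$.
\end{proof}

\subsection{A chain of isogenies}
Let $P\in\cA(K(X))$ be the generic point of $X$, and let $k$ be the algebraic closure of $K(\pi(P))$ in $\Omega$. Let $r\ge J\ge1$ be integers. We write $C_J$ for constants which may depend also on $J$, but not on $r$.

Both $\pi(P)$ and $\pi(P)^{(J)}$ are Gauss points, so an isometric $K$-automorphism of $k$ carries the second to the first. Hence there is a Gauss point $t_0\in S(k)$ with $t_0^{(J)}=\pi(P)$. Put $t_j=t_0^{(j)}$, and let
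\[
\varphi_j:\cA_{t_j}\lra\cA_{t_{j+1}}
\]
be the isogeny with kernel $\Sigma_1(t_j)$. The composition $\varphi_{j+s-1}\cdots\varphi_j$ has kernel $\Sigma_s(t_j)$. Choose $Q_j\in\cA_{t_j}(\Omega)$ with $\varphi_j(Q_j)=Q_{j+1}$ and $Q_J=P$. For $0\le j\le J$ put
\[
z_j=[p^r]Q_j,\qquad K_j=K(X)\bigl(t_j,\Sigma_{J-j}(t_j)\bigr),
\]
and let $Y_j\subset\cA$ be the Zariski closure of $z_j$ over $\Qbar$. Thus $Y_J=[p^r]X$.

\begin{lemma}
\label{lem:chain}
Let $0\le j,j'\le J$.
\begin{enumerate}
\item[(i)] The point $z_j$ is rational over $K_j$. The degree of $K_j/K(X)$ is at most $C$ times its residue degree, and $Y_j$ has at most $C$ conjugates over $K$.
\item[(ii)] For each $b$, all test points $y$ of $K_j$ of sufficiently large index satisfy $h(\iota_b(z_j(y)))\le C_J$, where $C_J$ is independent of $b$.
\item[(iii)] There is a point $z'\in\cA_{t_j}(\Omega)$, lying on a $K$-conjugate of $Y_{j'}$, such that $z_j-z'$ belongs to the formal group and has parameters of absolute value at most $C_Jp^{-r}$.
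\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=J-j$. The point $z_j$ is the image of $[p^{r-s}]P$ under the dual of $\varphi_{J-1}\cdots\varphi_j$, so it is rational over $K_j$. Proposition~\ref{prop:hecke} gives $[K_j:K(X)]\le Cp^{sm}$. The residue field of $K_j$ contains $\F_p(\bar t_j)=\F_p(\bar t_J)^{1/p^s}$, which is purely inseparable of degree $p^{sm}$ over $\F_p(\bar t_J)$. The residue fields $\F_p(\bar X)$ of $K(X)$ and $\overline{\F}_p(\bar X)$ of $\Qbar(X)$ are separable over $\F_p(\bar t_J)$. By linear disjointness, both $K_j/K(X)$ and $K_j\Qbar/\Qbar(X)$ have residue degree at least $p^{sm}$. In particular $[K_j\cap\Qbar:K]\le C$. This proves (i).

Let $y$ have index $i$. The coordinates of $t_j$ are algebraic over $K(X)$ and $h(x_i)$ is bounded, so $h(t_j(y))\le C_J$ for large $i$. Also $\hhat([b]z_j(y))=b^2p^{2r-s}\hhat(x_i)$ tends to zero. Now (ii) follows from \eqref{eq:tate}.

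Since $\Frob^s(\bar Q_j)=\bar P$, the reduction $\bar Q_j$ is a generic point of $\bar X$, and so is $\bar Q_{j'}$. Let $\mathcal Y$ be the closure of $Q_{j'}$ in the model of $\cA$ over $\mathfrak o$. It contains $\bar X$. It is flat over the local ring of the model of $S$ at the generic point of $\bar S$, because that ring is a discrete valuation ring. Its pullback along $t_j$ is thus a flat projective scheme of finite presentation over the valuation ring of $\Omega$, whose special fiber contains $\bar Q_j$. As $\Omega$ is algebraically closed, $\bar Q_j$ lifts to a point $Q'$ of this scheme.

The point $Q_j-Q'$ lies in the formal group and does not depend on $r$. In formal parameters we have $|[p]w|\le\max(|w|/p,|w|^2)$. So $z'=[p^r]Q'$ satisfies (iii).
\end{proof}

\subsection{Hecke stable subvarieties}
Let $A=\cA_{t_0}$, an abelian variety over $k$, and put $k_i=\Qbar(t_0,\Sigma_i(t_0))$. The points $(t_0,\Sigma_J(t_0))$ and $(t_1,\Sigma_J(t_1))$ are both generic on the geometrically irreducible variety $T_J$. So some $\sigma\in\mathrm{Aut}(k/\Qbar)$ carries the first to the second. It carries $\varphi_j$ to $\varphi_{j+1}$ for $j<J$. Define
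\[
\gamma=\sigma^{-1}\circ\varphi_0:A(k)\lra A(k).
\]
This is a semilinear isogeny. It sends irreducible closed subvarieties to irreducible closed subvarieties of the same dimension, and
\begin{equation}
\label{eq:gamma}
\gamma^j=\sigma^{-j}\circ\varphi_{j-1}\circ\cdots\circ\varphi_0\qquad(0\le j\le J).
\end{equation}

\begin{prop}
\label{prop:stable}
Let $Z\subset A$ be an irreducible closed subvariety. If $\rho\gamma^l(Z)=Z$ for some $l\ge1$ and $\rho\in\Gal(k/k_0)$, then $Z$ is a torsion translate of an abelian subvariety.
\end{prop}

\begin{proof}
Put $\psi=\rho\gamma^l$ and $q=p^l$. Then $\psi$ is the composition of a field automorphism with an isogeny multiplying the polarization by $q$. For an irreducible $W$ with $\psi(W)=W$, comparing degrees gives
\[
\#(\ker\psi^n\cap\Stab W)=q^{n\dim W}\qquad(n\ge1).
\]
Let $A_1$ be the identity component of $\Stab Z$. Then $\psi(A_1)=A_1$. Taking $W=Z$ and $W=A_1$ yields $q^{n\dim Z}\le[\Stab Z:A_1]\,q^{n\dim A_1}$ for all $n$. Hence $Z=z+A_1$ for some $z$. We may take $z$ in the orthogonal complement $A_2$ of $A_1$, which is also stable under $\psi$. Then $\psi(z)-z\in A_1\cap A_2$ is torsion.

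Let $M^*$ be the normalization of the closure of $M$ in the Satake compactification, polarized by the Hodge bundle $\lambda$. Through $t_0$ it defines a function field height on projective spaces over $k$. We claim that $\sigma$ preserves this height. The height can be computed after extending the constants to $\C$, and on any finite cover of $M^*$. Let $\Gamma(3)\subset\mathrm{Sp}(\Lambda)$ be the principal congruence subgroup. Let $T^*$ be the normalized closure of the image of $\cD$ in the Satake compactification for $\Gamma(3)\cap\varpi^{-1}\Gamma(3)\varpi$. It dominates $T_1$. The maps $\tau\mapsto\tau$ and $\tau\mapsto\varpi\tau$, which correspond to $t_0$ and $t_1=\sigma(t_0)$, extend to finite maps $T^*\lra M^*$. Both pull $\lambda$ back to the Hodge bundle of $T^*$, so they also have the same degree. Thus $t_0$ and $t_1$ define the same height, which proves the claim.

It follows that $\psi$ multiplies the associated N\'eron--Tate height on $A(k)$ by $q$. Since $\psi(z)-z$ is torsion, $z$ has height zero. By the Lang--N\'eron theorem \cite[Chapter~6, \S5]{Lang}, a nonzero multiple of $z$ lies in $A_0(\Qbar)$, where $A_0$ is the $k/\Qbar$-trace of $A$. On $A_0(\Qbar)$ the map $\psi$ is an endomorphism of $A_0$ multiplying the polarization by $q$. Its eigenvalues have modulus $\sqrt q$, so $\psi-1$ is an isogeny of $A_0$. Hence $z$ is torsion.
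\end{proof}

\section{Proof of the main result}
\label{sec:proof}

The two main steps are Propositions~\ref{prop:aux} and \ref{prop:count}. We choose the parameters in the following order: first small numbers $\eta,\theta\in(0,1/2]$, then $J$, and finally $r$, which is large in terms of the others. The constants $C$ are independent of all four.

We begin by choosing the embedding $\iota_b$. This is where the hypothesis $d<g$ is essential.

\begin{lemma}
\label{lem:b}
There is a power of two $b\le C^r$ with the following properties.
\begin{enumerate}
\item[(i)] Some irreducible $Z_0\subset\cA$, containing some $Y_{j_0}$, has $\deg_bZ_0\le\eta b^{2g}$.
\item[(ii)] Every irreducible $Z\subset\cA$ containing one of $Y_0,\dots,Y_J$ has $\deg_bZ\ge C^{-1}\eta b^{2g}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:degrees}, $\deg_bY_J\le C^rb^{2d}\le C^rb^{2g-2}$. As $r$ is large in terms of $\eta$, property (i) holds for some $b\le C^r$. Take the least such $b$. We have $b\ge2$, because $\eta<1$. For $Z$ as in (ii), minimality gives $C\deg_bZ\ge\deg_{b/2}Z>\eta(b/2)^{2g}$.
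\end{proof}

Fix this $b$ and put $\nu=r\deg_b\cA$, so that $\log(b\nu)\le Cr$. A \emph{form} is a polynomial $F$ on $(\bP^N)^3$ which is homogeneous of degree $\nu$ in each group of variables. We regard it as a section on $\cA$ through $\iota_b$. For a point $z$ of $\cA$, let $\ord_zF$ be the order of vanishing at $z$ of the restriction of $F$ to the fiber through $z$.

A \emph{chart} is the open subset of $\cA$ where a given homogeneous coordinate of $x$ and a given homogeneous coordinate of $[b]x$ are nonzero. In a chart, let $f$ be the dehomogenization of $F$. Since $[b]_*\partial_a=b\partial_a$, each $\partial_a$ sends an affine coordinate of $\iota_b(x)$ to a fixed polynomial in these coordinates, or to $b$ times such a polynomial. Therefore, for $|\alpha|\le\nu$, the derivative $\partial^\alpha f$ is a polynomial of degree at most $C\nu$. Each differentiation multiplies the size of the coefficients by at most $Cb\nu$ at the archimedean places, and by a bounded factor at finitely many other places. So, for $y\in\cA(\Qbar)$ in the chart, the linear form $F\mapsto\partial^\alpha f(y)$ has affine height at most
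\begin{equation}
\label{eq:linear}
Cr|\alpha|+C\nu\bigl(1+h(\iota_b(y))\bigr).
\end{equation}

\begin{prop}
\label{prop:aux}
One can fix $\eta$ and $\theta$, independently of $J$, so that the following holds. For every $J$ and all sufficiently large $r$ there is a form $F$ over $K$, not identically zero on $\cA$, such that $\ord_{z_j}F\ge\theta\nu$ for $0\le j\le J$.
\end{prop}

\begin{proof}
{\bf Step 1. Construction.} Choose monomials which give a basis for the forms modulo the ideal of $\iota_b(\cA)$, and let $W$ be their $K$-span. A general linear projection maps $\iota_b(\cA)$ birationally to a hypersurface of degree $\deg_b\cA\le\nu/2$ in $\bP^{D+1}$. Hence
\[
\dim W\ge\deg_b\cA\cdot\frac{(\nu/2)^D}{D!}\ge C^{-1}b^{2g}\nu^D.
\]
Let $W'\subset W$ consist of the forms of order at least $\nu$ at every point of every $K$-conjugate of $Y_{j_0}$.

Let $c$ be the codimension of $Z_0$. Since $Z_0$ dominates $S$, some $c$ of the fields $\partial_a$ are transverse to $Z_0$ at its generic point. A form has order at least $\nu$ along $Z_0$ as soon as its derivatives of order less than $\nu$ in these $c$ directions vanish on $Z_0$. There are at most $\nu^c$ such derivatives. By Chardin's theorem \cite{Cha}, an irreducible projective variety of dimension $e$ and degree $\delta$ has Hilbert function at most $\delta\binom{n+e}{e}$ in degree $n$. So each derivative imposes at most $\deg_bZ_0\cdot(C\nu)^{D-c}$ linear conditions. Lemmas~\ref{lem:chain}(i) and \ref{lem:b}(i) now give
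\[
\dim W-\dim W'\le C\eta b^{2g}\nu^D\le C\eta\dim W.
\]
We require $C\eta\le1/2$.

Over $\Qbar$, the annihilator of $W'$ is spanned by the linear forms $\partial^\alpha f(y)$ with $|\alpha|<\nu$, where $y$ runs over any Zariski dense subset of the union of the conjugates of $Y_{j_0}$. We use the specializations of $z_{j_0}$ at test points of large index, together with their conjugates. By Lemma~\ref{lem:chain}(ii) and \eqref{eq:linear}, these linear forms have height at most $Cr\nu+C_J\nu$. The height of the subspace $W'$ equals that of its annihilator, so it is at most $(\dim W-\dim W')(Cr\nu+C_J\nu)$. The Bombieri--Vaaler form of Siegel's lemma \cite[\S2.9]{BG} gives a nonzero $F\in W'$ with
\begin{equation}
\label{eq:hF}
h(F)\le\frac{h(W')}{\dim W'}+C\le C\eta r\nu+C_J\nu.
\end{equation}
We scale $F$ so that its coefficients are $\mathfrak p$-integral and one of them is $1$.

{\bf Step 2. Extrapolation.} Suppose that $\ord_{z_j}F<\theta\nu$ for some $j$. Choose a chart in which $\iota_b(z_j)$ has integral coordinates. Then
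\[
a:=\partial^\alpha f(z_j)\in K_j
\]
is nonzero for some $|\alpha|<\theta\nu$. By \eqref{eq:linear}, \eqref{eq:hF} and Lemma~\ref{lem:chain}(ii), its values at test points of large index have height at most $C(\eta+\theta)r\nu+C_J\nu$. Corollary~\ref{cor:liouville} and Lemma~\ref{lem:chain}(i) give
\begin{equation}
\label{eq:lower}
\log|a|\ge-C(\eta+\theta)r\nu-C_J\nu.
\end{equation}

Let $z'$ be given by Lemma~\ref{lem:chain}(iii) with $j'=j_0$. It has the same reduction as $z_j$. So $f(z'+w)$ is a power series with integral coefficients in the parameters $w$ of the formal group. It has no terms of degree less than $\nu$, because $F\in W'$. The derivations $\partial_a$ preserve integrality. Evaluating at $w=z_j-z'$ and using $|\alpha|\le\nu/2$, we find
\begin{equation}
\label{eq:upper}
\log|a|\le-\tfrac12r\nu\log p+C_J\nu.
\end{equation}
Fix $\eta$ and $\theta$ so that $C(\eta+\theta)\le\frac14\log p$, with $C$ as in \eqref{eq:lower}. This choice does not involve $J$. For large $r$, inequalities \eqref{eq:lower} and \eqref{eq:upper} are incompatible.
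\end{proof}

We now work in $A$. Let $V_0\subset A$ be the Zariski closure of $z_0$ over $k$, and put $V_j=\gamma^j(V_0)$ for $j\le J$. By \eqref{eq:gamma}, the closure of $V_j$ in $\cA$ over $\Qbar$ is $Y_j$. Hence
\begin{equation}
\label{eq:Vj}
\ord_zF\ge\theta\nu\qquad\text{for all }z\in V_0\cup\dots\cup V_J.
\end{equation}
For $0\le i\le J$ and integers $u\ge0$, put
\[
E(i,u)=\{z\in A(k):\ord_{\gamma^lz}F>u\text{ for }0\le l\le i\}.
\]
Since $\sigma$ fixes $F$, we may replace $\gamma^l$ here by $\varphi_{l-1}\cdots\varphi_0$. Thus $E(i,u)$ is a closed subset of $A$ defined over $k_i$. It is not all of $A$, because $t_0$ is generic and $F$ is not identically zero on $\cA$. Put $\nu_0=\lfloor\theta\nu/(g+1)\rfloor$. As $r$ is large, $\nu_0\ge\theta\nu/(g+2)$.

\begin{prop}
\label{prop:count}
For each $i\ge0$ there is an integer $n(i)\ge1$, independent of $J\ge i$ and of $r$, with the following property. For $0\le u\le\nu$, the irreducible components of $E(i,u)$ which lie in $E(i,u+\nu_0)$ and contain one of $V_0,\dots,V_J$ form at most $n(i)$ orbits under $\Gal(k/k_i)$.
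\end{prop}

Here two components are counted once if they are conjugate over $k_i$.

\begin{proof}
The field $k_i$ is the function field of $T_i$ over $\Qbar$. Over a dense open subset $T\subset T_i$, the quotients by the $p^l$-torsion of the universal subgroup give dominant quasi-finite morphisms
\[
q_l:\cA_T=\cA\times_ST\lra\cA\qquad(0\le l\le i),
\]
which extend the isogenies $\varphi_{l-1}\cdots\varphi_0$. They depend only on $i$ and commute with $[b]$. Let $H=\sum_lq_l^*H_b$, a base point free class on a projective model of $\cA_T$. By Lemma~\ref{lem:degrees},
\[
H\le C\,[b]^*\sum_lq_l^*(B+L_1).
\]
Hence $H^D\le C(i)b^{2g}$, where $C(i)$ depends only on $i$ and the fixed data.

The conjugacy classes to be counted correspond to distinct irreducible subvarieties $\cZ\subset\cA_T$ dominating $T$. The closure of $q_0(\cZ)$ contains some $Y_j$. So Lemma~\ref{lem:b}(ii) gives
\[
(H^{\dim\cZ}\cdot\cZ)\ge C^{-1}\eta b^{2g}.
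\]

Cover $\cA_T$ by the $(N+1)^{2i+2}$ open sets $U=\bigcap_lq_l^{-1}(U_l)$, where the $U_l$ are charts. It suffices to count those $\cZ$ which meet a given $U$ and have a given codimension $c$. Let $I$ be the ideal on $U$ generated by the functions $(\partial^\alpha f)\circ q_l$ with $|\alpha|\le u$ and $l\le i$, where $f$ is taken in the chart $U_l$. These functions come from sections of $C\nu H$. Each $\cZ$ is a component of the zero set of $I$. The maps $q_l$ are \'etale on fibers, so every generator of $I$ vanishes to order greater than $\nu_0$ along $\cZ$. Therefore $\mathcal O_{U,\cZ}/I$ has length at least $\nu_0^c/c!$.

Intersect successively $c$ general linear combinations of these sections. Before each step, discard the components which lie in the zero set of $I$ or outside $U$. No discarded component contains one of our $\cZ$. Since $U$ is smooth, each $\cZ$ occurs in the resulting cycle with multiplicity at least the length above. Since $H$ is nef, we obtain the B\'ezout inequality
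\[
\frac{\nu_0^c}{c!}\sum_{\cZ}(H^{D-c}\cdot\cZ)\le(C\nu)^cH^D.
\]
The number of $\cZ$ is thus at most $C\cdot C(i)\,\eta^{-1}\theta^{-c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\eta$ and $\theta$ as in Proposition~\ref{prop:aux}. Define
\[
i_0=0,\qquad i_{a+1}=i_a+n(i_a),\qquad J=i_g.
\]
Take $r$ large, and let $F$ be given by Proposition~\ref{prop:aux}. The sets $E_a=E(i_a,a\nu_0)$, for $0\le a\le g$, form a decreasing chain. By \eqref{eq:Vj}, we have $V_j\subset E_a$ whenever $j\le J-i_a$. Let $e_a$ be the largest dimension of a component of $E_a$ containing such a $V_j$. Then
\[
g-1\ge e_0\ge e_1\ge\dots\ge e_g\ge0,
\]
so $e_a=e_{a+1}$ for some $a<g$.

Let $Z$ be a component of $E_{a+1}$ of dimension $e_a$ containing some $V_j$ with $j\le J-i_{a+1}$. For $0\le l\le n(i_a)$ we have
\[
V_{j+l}\subset\gamma^l(Z)\subset E(i_a,(a+1)\nu_0)\subset E_a,\qquad j+l\le J-i_a.
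\]
By the maximality of $e_a$, each $\gamma^l(Z)$ is a component of $E_a$. Proposition~\ref{prop:count} shows that two of these $n(i_a)+1$ varieties are conjugate over $k_{i_a}$. So $\rho\gamma^{l'}(Z)=\gamma^l(Z)$ for some $l<l'$ and some $\rho\in\Gal(k/k_0)$.

By Proposition~\ref{prop:stable}, $\gamma^l(Z)$ is a torsion translate of an abelian subvariety of dimension $e_a<g$. Hence $V_{j+l}$ lies in a proper algebraic subgroup of $A$, and so does $V_0$. The point $[p^r]P=z_J$ is the image of $z_0$ under an isogeny. Therefore $P$ lies in a proper algebraic subgroup of the geometric generic fiber $\cA_{t_J}$. This contradicts the assumption that $X$ is generating.
\end{proof}

Corollary~\ref{cor:zhang} follows, because a nontorsion section of a geometrically simple abelian scheme is generating.

\section{Uniformity, and multiples of a section}
\label{sec:appl}

In this section we apply Theorem~\ref{main} twice. The first application uses fibered powers of a parameter space, in the spirit of \cite{DGH2}.

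\begin{proof}[Proof of Theorem~\ref{uniform}]
The irreducible subvarieties of degree at most $\delta$ form finitely many algebraic families. By Noetherian induction, it suffices to treat the members over a dense open subset of the base of one family. So let $\mathcal X\subset U\times\cA$ be flat over an irreducible variety $U$, with integral fibers $X_u$ of dimension $d<g$. We may assume that some $X_u$ is generating.

Fix $n>\dim U$. The $n$-th fibered power of $\mathcal X$ over $U$ is irreducible. Let $Z$ be the closure of its image in the abelian scheme $\cA^n\lra S^n$. Then $\dim Z\le nd+\dim U<ng$, and the CM fibers are dense in $S^n$.

Let $(s_1,\dots,s_n)$ be a generic point of $S^n$. For $i\ne j$, a common isogeny factor of $\cA_{s_i}$ and $\cA_{s_j}$ would be isotrivial, so there is none. Hence every abelian subvariety of $\prod_i\cA_{s_i}$ is a product. It follows that $X_u^n$ is generating when $X_u$ is. Since $Z\supset X_u^n$, the variety $Z$ is generating too.

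By Theorem~\ref{main}, there are $\epsilon>0$ and a multihomogeneous polynomial $\Phi$ which vanishes at all points of $Z$ of height at most $n\epsilon$, but not on all of $Z$. For $u$ in a dense open subset of $U$, it does not vanish identically on $X_u^n$. Let $\Xi$ be the set of points of $X_u$ with $\hhat\le\epsilon$, which we may assume nonempty. Then $\Phi$ vanishes on $\Xi^n$. Take the least $i\ge1$ such that $\Phi$ vanishes on $\Xi^i\times X_u^{n-i}$. Choose a point of $\Xi^{i-1}\times X_u^{n-i+1}$ where $\Phi\ne0$, and let only its $i$-th coordinate vary. This gives a hypersurface of degree at most $\deg\Phi$ which contains $\Xi$ but not $X_u$.
\end{proof}

Finally, we return to the equation $[n]P_t=Q_t$ studied in \cite{GHT}. For abelian schemes over a curve, its exact solutions are governed by a theorem of Barroero and Capuano \cite{BC}. Theorem~\ref{main} allows an error of small height. The deduction is that of \cite[Proposition~3.1]{GHT}.

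\begin{prop}
Let $S$ be a curve and $g\ge2$. Assume that $\cA$ has infinitely many CM fibers and no nonzero isotrivial factor. Let $P$ and $Q$ be sections, with $P$ generating. Then there exist $\epsilon>0$ and a finite set $S_0\subset S(\Qbar)$ such that
\[
\hhat([n]P_t-Q_t)>\epsilon
\]
for all $t\notin S_0$ and all integers $n$ for which $[n]P-Q$ is generating.
\end{prop}

\begin{proof}
By the Lang--N\'eron theorem, $P$ has positive canonical height on the generic fiber. So Silverman's specialization theorems \cite{Sil} give a constant $c$ with $\hhat(Q_t)\le c(1+\hhat(P_t))$ for all $t$. If $\hhat([n]P_t-Q_t)\le1$, then
\[
n^2\hhat(P_t)\le2+2c\bigl(1+\hhat(P_t)\bigr).
\]
By Theorem~\ref{main}, $\hhat(P_t)$ is bounded below by a positive constant outside a finite set. Outside that set, the inequality above bounds $|n|$. It remains to apply Theorem~\ref{main} to the finitely many generating sections $[n]P-Q$ with $n$ in this range.
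\end{proof}

\end{document}
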